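\documentclass{amsart}
\usepackage{amssymb,enumitem}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\G}{\mathbb G}
\newcommand{\CP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\CH}{\operatorname{CH}}
\newcommand{\cl}{\operatorname{cl}}
\newcommand{\cd}{\operatorname{cd}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Br}{\operatorname{Br}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\coker}{\operatorname{coker}}

\begin{document}

\title[Bloch's map on rationally connected varieties]{On Bloch's map for torsion zero-cycles on rationally connected varieties}
\author{Claude}
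\date{Autonomous unpublished manuscript}

\begin{abstract}
Alexandrou and Schreieder asked whether their extension of Bloch's map to arbitrary fields is injective on torsion zero-cycles of geometrically rationally connected varieties. We show that it is not. Injectivity fails for geometrically rational varieties with a rational point, at every invertible prime, over every infinite finitely generated field and every non-archimedean local field. It also fails for certain complex rationally connected varieties over their own function fields. Moreover, we construct geometrically rational threefolds over fields of cohomological dimension one with infinitely many classes of zero-cycles of degree zero. For these threefolds, the target of Bloch's map vanishes.
\end{abstract}

\maketitle

\section{Introduction}

Consider a smooth projective variety $X$ of dimension $d$ over a field $K$, and a prime $\ell\neq \operatorname{char}K$. Alexandrou and Schreieder \cite{AS} constructed a map
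\begin{align}\label{def:lambda}
\lambda_X:\CH_0(X)[\ell^\infty]\longrightarrow \frac{H^{2d-1}(X,\Q_\ell/\Z_\ell(d))}{M^{2d-1}(X)},
\end{align}
whose target is recalled in Section \ref{sec:prelim}. It refines Jannsen's cycle class map, and over algebraically closed fields it is Bloch's map \cite{Bloch}. Its injectivity is therefore the natural form of Roitman's theorem \cite{Roitman} over non-closed fields. Injectivity holds if $K$ is algebraically closed, if $K$ is finite \cite{KS,CTSS}, and if $d\leq 2$ \cite[Theorem 1.1]{AS}.

The main result of \cite{AS} is that $\lambda_X$ has a kernel for certain threefolds over suitably chosen fields. These threefolds have an elliptic curve as a factor. The introduction of \cite{AS} closes by asking whether $\lambda_X$ is injective when $X$ is geometrically rationally connected, and it singles out the base change of a rationally connected variety to its own function field. For such varieties the group $A_0(X)\subset \CH_0(X)$ of degree zero classes is torsion. A positive answer would thus embed its prime-to-characteristic part into quotients of \'etale cohomology groups. We answer both forms of the question in the negative.

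\begin{theorem}\label{thm:main}
Let $K$ be a field and let $\ell\neq\operatorname{char}K$ be a prime. Assume that $K(\sqrt{-1})$ has a discrete valuation whose residue field has a finite separable extension of degree divisible by $\ell$. Then there is a smooth projective geometrically rational $K$-variety $X$ with $X(K)\neq\emptyset$ such that $\lambda_X$ is not injective.
\end{theorem}

No extension of $K$ is made here. The hypothesis holds for infinite finitely generated fields, for non-archimedean local fields, and for function fields in at least two variables over any field. We obtain a complete answer over finitely generated fields.

\begin{corollary}\label{cor:fg}
Let $K$ be a finitely generated field and let $\ell\neq\operatorname{char}K$ be a prime. Then $\lambda_X$ is injective for all smooth projective geometrically rational $K$-varieties $X$ if and only if $K$ is finite. If $K$ is infinite, for instance if $K=\Q$, then Jannsen's map
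$$
\CH_0(X)[\ell^\infty]\longrightarrow H^{2d}_{cont}(X,\Z_\ell(d))
$$
has a nonzero kernel for some such $X$ with a rational point.
\end{corollary}

One may hope that a finer invariant from Galois cohomology restores injectivity. The test case is a field $F$ of cohomological dimension one. Over such a field, $A_0(X)=0$ for geometrically rational surfaces by a theorem of Colliot-Th\'el\`ene \cite{CT83}; see \cite[\S 11]{CT11} for further cases. Recent preprints \cite{TX,Wu} prove that the Griffiths group of one-cycles of a complex rationally connected variety vanishes, and \cite{Wu} deduces that $A_0(X)=0$ for rationally connected varieties over function fields of complex curves. Our second result shows that this vanishing does not extend to all fields of cohomological dimension one.

\begin{theorem}\label{thm:cd1}
For every prime $\ell$, there is a field $F$ of characteristic zero and cohomological dimension one, and a smooth projective geometrically rational $F$-variety $X$ of dimension $\max(3,\ell)$, with the following properties:
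\begin{enumerate}
\item differences of $F$-rational points generate an infinite subgroup of $\CH_0(X)/\ell$;
\item the target of $\lambda_X$ is zero, and the kernel of $\lambda_X$ is infinite.
\end{enumerate}
For $\ell\in\{2,3\}$, the threefold $X$ can be defined over $\Q(t)$.
\end{theorem}

In particular, $X(F)$ has infinitely many $R$-equivalence classes. For $\ell=3$, one can take a smooth model of the family of cubic surfaces
$$
(u^2+u+t)(x_0^3-2x_1^3)=(u^2+7u+t)(x_2^3-3x_3^3)
$$
over the $u$-line. A limit argument gives counterexamples over finitely generated fields in the smallest possible dimension.

\begin{corollary}\label{cor:threefold}
For $\ell\in\{2,3\}$, the map $\lambda_X$ is not injective for some smooth projective geometrically rational threefold with a rational point over a finitely generated extension of $\Q$.
\end{corollary}

The examples above degenerate to varieties that contain an anisotropic subvariety. For varieties defined over an algebraically closed field, we use a different argument.

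\begin{theorem}\label{thm:constant}
For every prime $\ell$, there is a smooth complex projective rationally connected variety $X$ such that $\lambda_{X_{\C(X)}}$ is not injective.
\end{theorem}

Theorems \ref{thm:main} and \ref{thm:cd1} both use a fibration over a conic that degenerates to two lines, with an anisotropic fibre over the node. This produces a zero-cycle none of whose exterior powers is divisible by $\ell$. For Theorem \ref{thm:main}, we use that the cohomology classes of these powers eventually vanish. For Theorem \ref{thm:cd1}, we choose a fibre that stays anisotropic over a field of cohomological dimension one.

Detecting zero-cycles by specialization is a classical idea; see in particular Koll\'ar \cite{Kollar}. Rationally connected varieties without zero-cycles of degree one over fields of cohomological dimension one were found by Colliot-Th\'el\`ene and Madore \cite{CTM,CT05}, and we adapt their construction. The proof of Theorem \ref{thm:constant} combines the method of Artin--Mumford and Colliot-Th\'el\`ene--Ojanguren \cite{AM,CTO} with a degeneration argument in the spirit of Gabber \cite{CT02}, and uses Schreieder's results on torsion orders \cite{Sch}.

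Coarser invariants were already known to miss zero-cycles. Parimala and Suresh \cite{PS} gave examples among quadric fibrations over $p$-adic curves. Colliot-Th\'el\`ene and Scavia \cite{CTS} showed that Jannsen's map can have a kernel on geometrically rational surfaces, where $\lambda_X$ is injective. Theorem \ref{thm:constant} is related to Ottem's recent threefold \cite{Ottem} with a cohomological, but no Chow-theoretic, decomposition of the diagonal.

Three points are not settled here. We do not determine the least dimension of a counterexample over a given field. We do not know whether the field in Theorem \ref{thm:cd1} can be $C_1$. Finally, the cycle in Theorem \ref{thm:constant} is a product of two classes of the form ``generic point minus base point'', and we do not claim that the corresponding class of $X$ itself lies in the kernel.

\section{Preliminaries}\label{sec:prelim}

Varieties are integral, separated and of finite type over a field. We call a proper scheme over a field \emph{$\ell$-anisotropic} if all its closed points have degree divisible by $\ell$. The $n$-th exterior power of $z\in\CH_0(X)$ is written $z^{\times n}\in \CH_0(X^n)$. For a field $E$ of characteristic zero, we put $E\{\{t\}\}=\bigcup_m E((t^{1/m}))$. This field has the same absolute Galois group as $E$.

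The group $M^{2d-1}(X)$ in \eqref{def:lambda} is the union of the images of the groups $N^{d-1}H^{2d-1}_{cont}(X_{0},\Q_\ell(d))$. Here $X_0$ runs through the models of $X$ over finitely generated subfields, and $N^{d-1}$ denotes the classes supported on a curve. We use the following properties of $\lambda_X$.

\begin{lemma}[{\cite[Lemmas 4.6--4.8]{AS}}]\label{lem:AS}
Let $X,X_1,X_2$ be smooth projective geometrically integral varieties over $K$.
\begin{enumerate}
\item\label{AS:limit} If $\lambda_X$ is not injective and $X$ is defined over a finitely generated subfield $K_0$, then injectivity already fails over a finitely generated extension of $K_0$ inside $K$.
\item\label{AS:Jannsen} Jannsen's cycle class map on $\CH_0(X)[\ell^\infty]$ factors through $\lambda_X$.
\item\label{AS:product} Let $z_i\in\CH_0(X_i)$. If $\ell^rz_2=0$ and the \'etale cycle class of $z_1$ modulo $\ell^r$ vanishes, then $\lambda_{X_1\times X_2}(z_1\times z_2)=0$.
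\end{enumerate}
\end{lemma}

\begin{lemma}\label{lem:target}
Let $F$ be a field of characteristic zero with $\cd F\leq 1$. Let $X$ be a smooth projective geometrically rationally connected $F$-variety. Then the target of $\lambda_X$ is zero.
\end{lemma}

\begin{proof}
Put $\Lambda=\Q_\ell/\Z_\ell$. Since $X_{\bar F}$ is simply connected, Poincar\'e duality shows that $H^{2d-1}(X_{\bar F},\Lambda)$ and $H^{2d-1}(X_{\bar F},\Z_\ell)$ vanish. The first vanishing and the Hochschild--Serre spectral sequence give
$$
H^{2d-1}(X,\Lambda(d))=H^1(F,H^{2d-2}(X_{\bar F},\Lambda(d))).
$$
By the second, $H^{2d-2}(X_{\bar F},\Lambda)$ is a quotient of $H^{2d-2}(X_{\bar F},\Q_\ell)$. The latter is spanned by classes of curves, by hard Lefschetz and because $H^2(X,\OO_X)=0$.

Hence there are finitely many smooth projective connected curves $f_j:C_j\to X$ such that
$$
\bigoplus_j H^0((C_j)_{\bar F},\Lambda(1))\longrightarrow H^{2d-2}(X_{\bar F},\Lambda(d))
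$$
is onto. As $\cd F\leq1$, this map stays onto after applying $H^1(F,-)$. Let $F_j$ be the field of constants of $C_j$. By Shapiro's lemma and Kummer theory, $H^{2d-1}(X,\Lambda(d))$ is generated by classes $f_{j\ast}(a\otimes \ell^{-r})$ with $a\in F_j^\ast$. Each $f_j$ and $a$ are defined over a finitely generated field, over which $f_{j\ast}(a)$ is a $\Z_\ell(d)$-class supported on a curve. So these generators lie in $M^{2d-1}(X)$.
\end{proof}

\section{Degenerations with an anisotropic node}\label{sec:node}

Let $R$ be a discrete valuation ring with fraction field $K$ and residue field $\kappa$. Let $t$ be a nonzero element of its maximal ideal, and put
$$
\mathcal C=\{uv=tw^2\}\subset\CP^2_R,\qquad C=\mathcal C_K\simeq\CP^1_K .
$$
The special fibre consists of the lines $D_0=\{v=0\}$ and $D_1=\{u=0\}$, which meet at $o=[0:0:1]$. The point $c_0=[1:0:0]$ of $C$ specializes to $D_0\setminus\{o\}$, and the point $c_1=[0:1:0]$ specializes to $D_1\setminus\{o\}$. The function
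\begin{align}\label{eq:h}
h=(u+v)/w
\end{align}
defines a morphism $\mathcal C\to\CP^1_R$ of degree two, with $h(o)=0$ and $h(c_0)=h(c_1)=\infty$. On $C$, it is \'etale outside the locus $h^2=4t$.

\begin{proposition}\label{prop:node}
Let $\mathcal X\to\mathcal C$ be a proper morphism whose fibre over $o$ is $\ell$-anisotropic over $\kappa$. For each $n\geq 1$, there is a homomorphism
$$
\epsilon_n:\CH_0(\mathcal X_K^n)\longrightarrow\Z/\ell
$$
which sends a $K$-point $(p_1,\dots,p_n)$ to $1$ if every $p_i$ specializes to a point over $D_0$, and to $0$ otherwise. In particular, if $p_0,p_1\in\mathcal X(K)$ lie over $c_0,c_1$, then
$$
(p_0-p_1)^{\times n}\notin\ell\cdot\CH_0(\mathcal X_K^n)\qquad\text{for all }n\geq1 .
$$
\end{proposition}

\begin{proof}
Let $Y$ be the special fibre of $\mathcal X$, and let $Y_i\subset Y$ be the preimage of $D_i$. Then $Y^n$ is the union of the closed subsets
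$$
Z=Y_0^n\qquad\text{and}\qquad Z'=\bigcup_i\pr_i^{-1}(Y_1).
$$
A closed point of $Z\cap Z'$ has a coordinate in $Y_0\cap Y_1$, so its degree is divisible by $\ell$.

For a zero-cycle on $Y^n$, let $e$ denote the degree modulo $\ell$ of its part supported on $Z$. Let $g$ be a nonzero rational function on an integral curve $D\subset Y^n$. If $D\subset Z$, then $e(\operatorname{div}g)=0$ because $D$ is proper. Otherwise $D\subset Z'$, and $e(\operatorname{div}g)=0$ because only points of $Z\cap Z'$ contribute. Thus $e$ descends to $\CH_0(Y^n)$.

We define $\epsilon_n$ as the composition of $e$ with the specialization map $\CH_0(\mathcal X_K^n)\to\CH_0(Y^n)$ of \cite[\S 20.3]{Fulton}. In the expansion of $(p_0-p_1)^{\times n}$, only the term $(p_0,\dots,p_0)$ contributes. Hence $\epsilon_n((p_0-p_1)^{\times n})=1$.
\end{proof}

\section{Exterior powers of zero-cycles}

Over a finite field, a geometrically integral variety is never $\ell$-anisotropic. To allow finite residue fields, we apply Proposition \ref{prop:node} only after an auxiliary transcendental extension.

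\begin{proposition}\label{prop:norm}
Let $R$ be a discrete valuation ring with fraction field $K$. Assume that the residue field $\kappa$ has a separable extension $\kappa'$ of degree $\ell$. Then there is a smooth projective geometrically rational $K$-variety $X$ of dimension $\ell$ with points $p_0,p_1\in X(K)$ such that
$$
(p_0-p_1)^{\times n}\notin\ell\cdot\CH_0(X^n)\qquad\text{for all }n\geq1.
$$
\end{proposition}

\begin{proof}
Let $t$ be a uniformizer. Lift $\kappa'$ to a finite \'etale $R$-algebra $S$ by lifting the minimal polynomial of a primitive element. Let $L$ be the fraction field of $S$, and let $N(x)$, $x=(x_1,\dots,x_\ell)$, be the norm form of $S/R$ in some basis. The closure of the graph of the norm on the torus $T=R_{L/K}\G_m$ is
$$
\bar V=\{y_0N(x)=y_1x_0^\ell\}\subset\CP^\ell_K\times\CP^1_K .
$$
The fan of its normalization is projective and invariant under the symmetric group $\mathfrak S_\ell$, through which the Galois group acts. It has a smooth projective $\mathfrak S_\ell$-invariant refinement. This combinatorial fact follows, for example, from equivariant resolution over $\C$; see also \cite{CTHS}. By Galois descent, we obtain a smooth projective toric $T$-variety $V\to\bar V$. The morphism $y_1/y_0:V\to\CP^1$ is smooth over $\G_m$. Indeed, over $\bar K$ the norm character has a section, which trivializes this morphism over $\G_m$.

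With $C$ and $h$ as in Section \ref{sec:node}, put
$$
f=\frac{t(1+h)}{1+th}:C\longrightarrow\CP^1,\qquad X=V\times_{\CP^1,f}C .
$$
The map $f$ is \'etale over $0$ and $\infty$, because $1-4t$ and $1-4t^3$ are nonzero. Hence $X$ is smooth and projective. It is flat over $C$, and its generic fibre becomes a split toric variety over $\bar K(C)$. So $X$ is geometrically rational. Since $f(c_i)=1$, we have the $K$-points $p_i=(1,c_i)$, where $1\in T(K)$.

Let $s$ be an indeterminate, and consider
$$
R'=R[s]_{(t)}[\rho]/(s\rho^\ell-t).
$$
This is a discrete valuation ring with residue field $\kappa(s)$. Let $K'$ be its fraction field. The substitution $x=\rho x'$ gives a $C$-morphism from $X_{K'}$ to the generic fibre of
$$
\mathcal X=\{(w+t(u+v))\,N(x')=s\,(w+u+v)\,x_0^\ell\}\subset\CP^\ell_{R'}\times_{R'}\mathcal C_{R'} .
$$
The fibre of $\mathcal X$ over $o$ is the hypersurface $N_{\kappa'/\kappa}(x')=sx_0^\ell$ over $\kappa(s)$. We claim that it is $\ell$-anisotropic.

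Let $E/\kappa(s)$ be finite of degree prime to $\ell$. There is a place of $E$ over $s=0$ whose ramification index and residue degree are both prime to $\ell$. The extension $\kappa'/\kappa$ stays a field over the residue field of this place. So for $x'\neq0$ in $E^\ell$, the element $N_{\kappa'/\kappa}(x')$ is nonzero and has valuation divisible by $\ell$. For $x_0\neq0$, the valuation of $sx_0^\ell$ is prime to $\ell$. This proves the claim.

The result now follows from Proposition \ref{prop:node}, after base change to $K'$ and pushforward to $\mathcal X_{K'}^n$.
\end{proof}

In cohomology, on the other hand, high exterior powers vanish.

\begin{lemma}\label{lem:nilpotent}
Let $K'/K$ be a finite separable extension with $\sqrt{-1}\in K'$. Let $Y$ be a smooth projective geometrically integral $K$-variety, and let $z=\Tr_{K'/K}(a)$ for some $a\in A_0(Y_{K'})$. For $n\gg0$, the cycle class of $z^{\times n}$ vanishes modulo every power of $\ell$.
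\end{lemma}

\begin{proof}
The variety $Y_{K'}$ and the cycle $z_{K'}$ are defined over a finitely generated subfield $K_0\subset K'$ containing $\sqrt{-1}$. The number $c=\cd_\ell K_0$ is finite \cite[II.4]{Serre}. Since $z$ has degree zero, its class over $K_0$ lies in the first step of the Hochschild--Serre filtration. This filtration is multiplicative, so the class of $z_{K'}^{\times m}$ vanishes for $m>c$. The projection formula gives
$$
z^{\times(m+1)}=\Tr_{K'/K}\bigl(a\times z_{K'}^{\times m}\bigr).
$$
As cycle classes commute with traces and products, the lemma follows.
\end{proof}

\section{A construction of Colliot-Th\'el\`ene and Madore}

We adapt \cite{CTM,CT05} to place an anisotropic variety and an isotropic one in a single family with rational fibres.

\begin{proposition}\label{prop:family}
For every prime $\ell$, there are a finitely generated field $k$ of characteristic zero, an open subset $U\subset\CP^1_k$ containing $0$ and $\infty$, and a smooth projective morphism $\mathcal W\to U$ of relative dimension $\max(2,\ell-1)$ such that:
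\begin{enumerate}[label=(\roman*)]
\item the generic fibre becomes rational over $\bar k(U)$;
\item the fibre $W_\infty$ has a $k$-point;
\item the fibre $W_0$ is $\ell$-anisotropic over some extension $F_0/k$ with $\cd F_0\leq1$.
\end{enumerate}
For $\ell\leq3$, one can take $k=\Q$.
\end{proposition}

We first recall a congruence for Euler characteristics; cf.\ \cite{ELW}.

\begin{lemma}\label{lem:chi}
Let $g:Z\to Y$ be a surjective morphism of projective varieties over a field of characteristic zero. Assume that $\dim Z=\ell-1$ and that $Y$ is $\ell$-anisotropic. Then
$$
\chi(\OO_Z)\equiv\deg(g)\cdot\chi(\OO_Y)\pmod\ell,
$$
where $\deg(g)=0$ if $\dim Y<\dim Z$.
\end{lemma}

\begin{proof}
Consider the class $[Rg_\ast\OO_Z]-\deg(g)[\OO_Y]$ in the Grothendieck group of coherent sheaves on $Y$. By d\'evissage and resolution of singularities, it is an integral combination of pushforwards of classes $[\OO_B]$, with $B$ smooth and projective of dimension $b\leq\ell-2$. Each such $B$ maps to $Y$, so its Chern numbers are divisible by $\ell$. The denominators of the $b$-th Todd polynomial involve only primes $\leq b+1$. Thus $\ell$ divides $\chi(\OO_B)$ by Riemann--Roch.
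\end{proof}

\begin{lemma}\label{lem:tower}
Let $W$ be a smooth projective geometrically rational $\ell$-anisotropic variety over a field $k$ of characteristic zero. Let $\Gamma$ be the image of the absolute Galois group in $\operatorname{Aut}(\Pic W_{\bar k})$. Assume that:
\begin{enumerate}[label=(\alph*)]
\item some $\ell$-subgroup of $\Gamma$ has invariants $\Z\cdot K_W$;
\item either $\dim W=\ell-1$, or $\ell=2$ and $W$ is a quartic del Pezzo surface.
\end{enumerate}
Then $W$ is $\ell$-anisotropic over some extension $F_0/k$ with $\cd F_0\leq1$.
\end{lemma}

\begin{proof}
Call an extension $E/k$ good if $W_E$ is $\ell$-anisotropic and the absolute Galois group of $E$ has image of index prime to $\ell$ in $\Gamma$. Increasing unions of good fields are good, and so are their finite extensions of degree prime to $\ell$. If $E$ is good, then the Galois invariants of $\Pic W_{\bar E}$ are $\Z\cdot K_W$ by (a). Hence $\Pic W_E=\Z\cdot K_W$, and $\Br E\to\Br E(W)$ is injective.

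Let $E$ be good and let $P$ be a Severi--Brauer variety of dimension $\ell-1$ over $E$. We claim that $E(P)$ is good. The Galois image does not change, so only anisotropy needs proof. This is clear if $P$ is split, so assume that $P$ is not split. Then $P$ is $\ell$-anisotropic.

Suppose that $W_{E(P)}$ has a closed point of degree prime to $\ell$. Let $Z\subset P\times W_E$ be its closure, and let $D$ be the image of $Z$ in $W_E$. Lemma \ref{lem:chi}, applied to $Z\to P$, shows that $\chi(\OO_Z)$ is prime to $\ell$. Applied to $Z\to D$, it then shows that $\dim D=\ell-1$, and that $\deg(Z/D)$ and $\chi(\OO_D)$ are prime to $\ell$.

If $\dim W=\ell-1$, then $D=W_E$. The class of $P$ has order $\ell$ and vanishes in $\Br E(Z)$, so it vanishes in $\Br E(W)$. This contradicts the injectivity noted above. If $\ell=2$ and $W$ is a quartic del Pezzo surface, then $D\sim-mK_W$ for some $m$. Hence $\chi(\OO_D)=-2m(m-1)$ is even, again a contradiction. The claim follows.

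We now alternate two operations countably many times. The first is to pass to the fixed field of a pro-$\ell$ Sylow subgroup of the absolute Galois group. The second is to split, one after another, all cyclic algebras of degree $\ell$ by function fields of Severi--Brauer varieties. The union $F_0$ is good, its absolute Galois group is pro-$\ell$, and all cyclic algebras of degree $\ell$ over it are split. In particular $F_0$ contains $\mu_\ell$, and $H^2(F_0,\Z/\ell)=0$ by Merkurjev--Suslin \cite{MS}. Hence $\cd F_0\leq1$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:family}]
We write $h$ for the coordinate on $\CP^1$. In each case, $U$ is the locus where the family is defined and smooth. We check (i), (ii) and the hypotheses of Lemma \ref{lem:tower} for $W_0$.

\smallskip
\emph{The case $\ell=2$.} Put $(d_1,\dots,d_5)=(-2,3,-5,7,-11)$ and $e_i=(i+d_ih)/(1+h)$. Let $W_h\subset\CP^4$ be given by
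$$
\sum_{i=1}^5\frac{e_i^{\,j}\,d_ix_i^2}{\prod_{m\neq i}(e_i-e_m)}=0\qquad(j=0,1).
$$
This is a smooth quartic del Pezzo surface whenever the $e_i$ are distinct. The equations say that $d_ix_i^2=q(e_i)$ for all $i$, for some polynomial $q$ of degree at most two. Thus $W_h$ contains the line $x_i=(a+be_i)/\sqrt{d_i}$, which gives (i). Taking $q(T)=T$ shows that $W_\infty$ contains $[1:\dots:1]$.

For a point of $W_0$, the identity $q(1)-3q(2)+3q(3)-q(4)=0$ reads
$$
2x_1^2+9x_2^2+15x_3^2+7x_4^2=0 .
$$
For a real point, this forces $q=0$ and hence $x=0$. So $W_0$ has no real point and is $2$-anisotropic over $\Q$.

If all $d_i$ in the equations of $W_0$ are replaced by $1$, then the sixteen lines $x_i=\pm(a+bi)$ are defined over $\Q$. The surface $W_0$ is the twist of this split surface by a surjection of the Galois group onto the group $\mu_2^5/\mu_2$ of sign changes. The quotient by this group is a plane, so the invariant part of the Picard group has rank one. Since $K_{W_0}$ is primitive, (a) holds.

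\smallskip
\emph{The case $\ell=3$.} Let $W_h\subset\CP^3$ be the cubic surface
$$
(1+h)(x_0^3-2x_1^3)=(7+h)(x_2^3-3x_3^3).
$$
It contains the lines $x_0=\alpha x_1$, $x_2=\beta x_3$ with $\alpha^3=2$ and $\beta^3=3$. Among them are two skew lines, which gives (i). The surface $W_\infty$ contains $[1:0:1:0]$.

Neither $2$ nor $3$ is a cube modulo $7$. Over an extension of $\Q_7$ of degree prime to $3$, the forms $x_0^3-2x_1^3$ and $x_2^3-3x_3^3$ are therefore anisotropic, and their nonzero values have valuation divisible by $3$. The valuation of $7$ is prime to $3$. Hence $W_0$ is $3$-anisotropic over $\Q$.

Over $\Q(\mu_3)$, the Fermat cubic is split, and $W_0$ is its twist by a surjection onto the diagonal group $\mu_3^4/\mu_3$. The quotient is again a plane, and (a) follows as before.

\smallskip
\emph{The case $\ell\geq5$.} Let $L/\Q$ be cyclic of degree $\ell$, and put $Q=R_{L/\Q}\CP^1$. Let $H$ be the very ample line bundle on $Q$ of geometric multidegree $(1,\dots,1)$. Let $k$ be the function field of $|H|$, and let $W_0$ be the generic member. Choose a smooth member $W_\infty$ through a rational point of $Q$, and let $\mathcal W$ be the pencil that they span. Over $\bar k(h)$, projection to $(\CP^1)^{\ell-1}$ is birational. So (i) and (ii) hold.

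By the Lefschetz theorem, $\Pic(W_0)_{\bar k}=\Z^\ell$, with $\Z/\ell$ acting by cyclic permutations. As $K_{W_0}=-H$, condition (a) holds. The universal divisor is a projective bundle over $Q$, whose relative hyperplane class comes from $|H|$. Hence the restriction $\CH_1(Q)\to\CH_0(W_0)$ is onto. Every one-cycle on $Q$ has multidegree $(m,\dots,m)$ for some $m$, and so has $H$-degree $m\ell$. Thus $W_0$ is $\ell$-anisotropic.
\end{proof}

\section{Gabber's argument for a rationally connected variety}\label{sec:Gabber}

Let $k$ be an algebraic closure of $\C(t)$, and identify $\mu_\ell$ with $\Z/\ell$. Let $y_0,y_1,y_2$ be coordinates on $\CP^2_k$, and put $y_i'=y_i+t(y_0+y_1+y_2)$. Consider the symbols
$$
\alpha=(y_1/y_0,\,y_2/y_0),\qquad\alpha'=(y'_1/y'_0,\,y'_2/y'_0)\qquad\text{in }\Br k(\CP^2)[\ell].
$$
Let $B\to\CP^2_k$ be a smooth projective variety whose generic fibre is a Severi--Brauer variety with class $\alpha-\alpha'$. It is rationally connected by \cite{GHS}. We fix a point $b_0\in B(k)$.

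\begin{lemma}\label{lem:unramified}
The image of $\alpha$ in $\Br k(B)$ lies in $\Br B$.
\end{lemma}

\begin{proof}
By purity, it suffices to check the residue along a prime divisor of $B$. Let $x\in\CP^2$ be the image of its generic point. We have $\alpha=\alpha'$ in $\Br k(B)$. So the residue vanishes unless $x$ lies on both $\Delta=\{y_0y_1y_2=0\}$ and $\Delta'=\{y'_0y'_1y'_2=0\}$.

No vertex of $\Delta$ lies on $\Delta'$. In the remaining case, $x$ is therefore a closed point on exactly one side of $\Delta$. We can then write $\alpha=\pm(g,g')$ with $g'$ a unit at $x$. The residue is a power of $g'(x)\in k^\ast$, and hence is trivial.
\end{proof}

\begin{proposition}\label{prop:Gabber}
For every field $F\supset\C$, there are a field $\Omega$ containing $F$ and $k$, and a point $p\in B(\Omega)$, with the following property. Let $Y$ be a smooth projective $F$-variety, and let $\delta$ be a difference of two $F$-points with $\delta\notin\ell\cdot\CH_0(Y)$. Then
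$$
\delta\times(p-b_0)\notin\ell\cdot\CH_0(Y_\Omega\times_\Omega B_\Omega).
$$
\end{proposition}

\begin{proof}
Let $a,b$ be indeterminates, and let $\Omega$ be the algebraic closure of $F(a,b,t)$ in $F(a,b)\{\{t\}\}$. It contains a copy of $k$, over which $a$ and $b$ are algebraically independent. At the point $[1:a:b]\in\CP^2(\Omega)$, each $y_i'/y_i$ is congruent to $1$ modulo $t$, and so is an $\ell$-th power. Thus $\alpha-\alpha'$ vanishes there. The point therefore lifts to some $p\in B(\Omega)$. We have $\alpha(p)=(a,b)$ and $\alpha(b_0)=0$.

For an extension $E/F$, consider Rost's group \cite{Rost}
$$
A(E,j)=\coker\Bigl(\bigoplus_{x\in (Y_E)_{(1)}}H^{j+1}(\kappa(x),\Z/\ell)\stackrel{\partial}\longrightarrow\bigoplus_{x\in (Y_E)_{(0)}}H^{j}(\kappa(x),\Z/\ell)\Bigr).
$$
The sum of these groups is a module over $H^\ast(E,\Z/\ell)$, and $A(E,0)=\CH_0(Y_E)/\ell$.

Send a closed point $q\in Y_\Omega\times B_\Omega$ to the corestriction of $\alpha(q)$ to $\pr_1(q)$. For a rational function $g$ on a curve, this sends $\operatorname{div}g$ to $\pr_{1\ast}\partial((g)\cup\alpha)$ by Lemma \ref{lem:unramified}. Since proper pushforward commutes with $\partial$, we get a homomorphism
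$$
\CH_0(Y_\Omega\times B_\Omega)/\ell\longrightarrow A(\Omega,2),\qquad\delta\times(p-b_0)\longmapsto(a,b)\cdot\delta .
$$

Suppose that $(a,b)\cdot\delta=0$. Then this already holds over a finite extension $E\subset\Omega$ of $F(a,b,t)$. The $t$-adic valuation on $E$ is discrete, with residue field $F(a,b)$. If $\pi$ is a uniformizer, then $(\pi,a,b)\cdot\delta=0$ in $A(E,3)$.

A divisorial valuation of $E/F$ with residue field $\kappa$ induces a boundary map $A(E,j)\to A(\kappa,j-1)$; see \cite[\S\S3--5]{Rost}. As $\delta$ is supported on $F$-points, this map sends $\xi\cdot\delta$ to $\pm\partial(\xi)\cdot\delta$. Taking residues successively at $\pi$, $a$ and $b$ gives $\delta=0$ in $\CH_0(Y)/\ell$, contrary to our assumption.
\end{proof}

\section{Proof of the main results}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The residue field in the hypothesis has a finite Galois extension whose group contains an element of order $\ell$. Lift the fixed field of this element to an unramified extension of $K(\sqrt{-1})$. This gives a finite separable extension $K'/K$ containing $\sqrt{-1}$ to which Proposition \ref{prop:norm} applies. Let $X'$, $p_0$ and $p_1$ be the resulting $K'$-variety and points.

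The Weil restriction $Y=R_{K'/K}X'$ is smooth, projective and geometrically rational. The point $p_1$ defines a $K$-point of $Y$. We have $Y_{K'}=X'\times Y'$ for a $K'$-variety $Y'$, and this point has the form $(p_1,y)$. Put
$$
z=\Tr_{K'/K}\bigl((p_0,y)-(p_1,y)\bigr)\in A_0(Y).
$$
Over a separable closure of $K$, the variety $Y$ is the product of the conjugates of $X'$. The cycle $z$ is a sum of one term for each factor, and each term is a difference of two points that differ only in that factor. So the projection of the cycle $z_{K'}$ to $X'$ is $p_0-p_1$. By Proposition \ref{prop:norm},
\begin{align}\label{eq:powers}
z^{\times n}\notin\ell\cdot\CH_0(Y^n)\qquad\text{for all }n\geq1 .
\end{align}

Since $Y$ is geometrically rational, $z$ is torsion. Choose $m$ prime to $\ell$ and $r\geq1$ with $\ell^rmz=0$. By Lemma \ref{lem:nilpotent}, there is an $n$ such that the cycle class of $z^{\times n}$ vanishes modulo $\ell^r$. Let $X=Y^{n+1}$. The $\ell^r$-torsion class $z^{\times n}\times mz$ is nonzero by \eqref{eq:powers}, and it lies in the kernel of $\lambda_X$ by Lemma \ref{lem:AS}\eqref{AS:product}.
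\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:fg}]
Over finite fields, injectivity is known by \cite{KS,CTSS}. If $K$ is infinite, then $K(\sqrt{-1})$ has a discrete valuation with finitely generated residue field. Every finitely generated field has a separable extension of degree $\ell$, so Theorem \ref{thm:main} applies. The last assertion follows from Lemma \ref{lem:AS}\eqref{AS:Jannsen}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cd1}]
Take $k$, $\mathcal W\to U$ and $F_0$ as in Proposition \ref{prop:family}. Extend $\mathcal W$ to a smooth projective variety $V\to\CP^1_k$. Over $K=k(t)$, put
$$
X=V_K\times_{\CP^1,h}C,
$$
with $h$ as in \eqref{eq:h}. The branch points $\pm2\sqrt t$ of $h$ are transcendental over $k$, so they lie in $U$. Hence $X$ is smooth and projective of dimension $\max(3,\ell)$. By (i), it is geometrically rational. By (ii), it has $K$-points $p_0,p_1$ over $c_0,c_1$.

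Let $\Omega=F_0\{\{t\}\}$, so that $\cd\Omega\leq1$. Over each ring $F_0[[t^{1/m}]]$, the model $V\times_{\CP^1}\mathcal C$ has fibre $(W_0)_{F_0}$ over $o$. By (iii), Proposition \ref{prop:node} applies to it. This already shows that $p_0-p_1\notin\ell\cdot\CH_0(X_\Omega)$.

To obtain infinitely many classes, we construct a field with many embeddings into $\Omega$. Let $E_0=\bigcup_nK(X^n)$, with tautological points $\eta_1,\eta_2,\ldots\in X(E_0)$. Consider a finite extension $E'/E$ and a Severi--Brauer variety $P'$ over $E'$. Then $P=R_{E'/E}P'$ is smooth and geometrically integral, and $P'$ splits over $E'\otimes_EE(P)$. By diagonal enumeration, we find a tower of countable fields
$$
E_0\subset E_1\subset E_2\subset\cdots,\qquad E_{i+1}=E_i(P_i),
$$
with each $P_i$ of this form, such that all finite extensions of $F=\bigcup_iE_i$ have trivial Brauer group. Thus $\cd F\leq1$.

We use the following observation. Let $E\subset\Omega$ be countable, and let $P$ be a smooth geometrically integral $E$-variety. Then every $t$-adic neighbourhood of a point of $P(\Omega)$ contains a point lying over the generic point of $P$. Indeed, choose \'etale coordinates at the given point. Since $t$-adic balls are uncountable, we can perturb their values slightly to make them algebraically independent over $E$. Hensel's lemma then gives the required point.

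Fix $j\geq1$. By the observation, there is a $K$-embedding $E_0\hookrightarrow\Omega$ under which $\eta_j$ has the same specialization as $p_0$, and every other $\eta_i$ has the same specialization as $p_1$. Since $\cd\Omega\leq1$, we have $P_i(\Omega)\neq\emptyset$ for any embedding $E_i\hookrightarrow\Omega$. So the observation extends our embedding step by step to an embedding $\iota_j:F\hookrightarrow\Omega$.

Suppose that a finite sum $\sum_in_i(\eta_i-p_1)$ lies in $\ell\cdot\CH_0(X_F)$. After applying $\iota_j$, this relation holds over some $F_0((t^{1/m}))$. The map $\epsilon_1$ of Proposition \ref{prop:node} then gives $n_j\equiv0\pmod\ell$. Hence the classes $\eta_i-p_1$ are linearly independent in $\CH_0(X_F)/\ell$, which proves (1) for $X_F$. In particular, $F$ is not algebraically closed, so $\cd F=1$.

The group $A_0(X_F)$ is torsion, so its $\ell$-primary part is infinite. Assertion (2) now follows from Lemma \ref{lem:target}.
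\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:threefold}]
The threefold just constructed and the point $p_0$ are defined over $\Q(t)$. The claim follows from Theorem \ref{thm:cd1} and Lemma \ref{lem:AS}\eqref{AS:limit}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:constant}]
Let $Y$ be a smooth complex projective rationally connected variety with generic point $\eta_Y$ and a closed point $y$. Put $\delta=\eta_Y-y\in A_0(Y_{\C(Y)})$. The order $N$ of $\delta$ is the torsion order of $Y$. By the action of correspondences, $N$ kills $A_0(Y_E)$ for every field $E\supset\C$.

By \cite[Theorem 1.1]{Sch}, the torsion order of a very general complex Fano hypersurface of degree $e\geq4$ and dimension $n$ is divisible by every positive integer at most $e-\log_2n$. Taking $e=n+1$ large, we may thus choose $Y$ such that $H^\ast(Y,\Z)$ is torsion-free and $\ell$ divides $N$. Then
\begin{align}\label{eq:delta}
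\delta\notin\ell\cdot\CH_0(Y_{\C(Y)}).
\end{align}
Indeed, if $\delta=\ell\delta'$, then $\delta'$ has degree zero, and so $(N/\ell)\delta=N\delta'=0$.

We claim that the cycle class of $\delta$ vanishes modulo every power of $\ell$. By the K\"unneth formula, the class of the diagonal is $[Y\times y]+\sum_ia_i\otimes a_i'$, where the $a_i$ are integral classes of positive degree. By Bloch--Srinivas \cite{BS}, a nonzero multiple of each $a_i$ vanishes on a dense Zariski open subset. The direct limit of the groups $H^\ast(Y^\circ,\Z)$ over such subsets $Y^\circ$ is torsion-free \cite[Th\'eor\`eme 3.1]{CTV}. So the $a_i$ themselves vanish at the generic point, and the claim follows.

Let $k$, $B$ and $b_0$ be as in Section \ref{sec:Gabber}, and let $\eta_B$ be the generic point of $B$. The variety $X=Y_k\times B$ is rationally connected. Consider
$$
z=\delta\times(\eta_B-b_0)\in\CH_0(X_{k(X)}).
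$$
Suppose that $z$ is divisible by $\ell$. Then the correspondence
$$
(\Delta_Y-Y\times y)\times(\Delta_B-B\times b_0)
$$
on $X$ is the sum of a multiple of $\ell$ and a cycle that does not dominate the first copy of $X$. It therefore acts as zero on $\CH_0(X_\Omega)/\ell$ for every field $\Omega\supset k$. Take $\Omega$ and $p$ from Proposition \ref{prop:Gabber} with $F=\C(Y)$. Applying the correspondence to the point $(\eta_Y,p)$ shows that $\delta\times(p-b_0)$ is divisible by $\ell$. By \eqref{eq:delta}, this contradicts Proposition \ref{prop:Gabber}.

Finally, choose $m$ prime to $\ell$ such that $m(\eta_B-b_0)$ is $\ell$-power torsion. Then $mz\neq0$, while $\lambda_{X_{k(X)}}(mz)=0$ by the claim and Lemma \ref{lem:AS}\eqref{AS:product}. Since $k$ is isomorphic to $\C$ as an abstract field, the theorem follows.
\end{proof}

\begin{thebibliography}{CTHS}

\bibitem[AS]{AS} T.~Alexandrou and S.~Schreieder, \emph{On Bloch's map for torsion cycles over non-closed fields}, Forum Math. Sigma \textbf{11} (2023); arXiv:2210.03201.

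\bibitem[AM]{AM} M.~Artin and D.~Mumford, \emph{Some elementary examples of unirational varieties which are not rational}, Proc. London Math. Soc. \textbf{25} (1972), 75--95.

\bibitem[Bl]{Bloch} S.~Bloch, \emph{Torsion algebraic cycles and a theorem of Roitman}, Compositio Math. \textbf{39} (1979), 107--127.

\bibitem[BS]{BS} S.~Bloch and V.~Srinivas, \emph{Remarks on correspondences and algebraic cycles}, Amer. J. Math. \textbf{105} (1983), 1235--1253.

\bibitem[CT83]{CT83} J.-L.~Colliot-Th\'el\`ene, \emph{Hilbert's Theorem 90 for $K_2$, with application to the Chow groups of rational surfaces}, Invent. Math. \textbf{71} (1983), 1--20.

\bibitem[CT02]{CT02} J.-L.~Colliot-Th\'el\`ene, \emph{Exposant et indice d'alg\`ebres simples centrales non ramifi\'ees}, with an appendix by O.~Gabber, Enseign. Math. \textbf{48} (2002), 127--146.

\bibitem[CT05]{CT05} J.-L.~Colliot-Th\'el\`ene, \emph{Fields of cohomological dimension one versus $C_1$-fields}, in: Algebra and Number Theory, Hindustan Book Agency, 2005.

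\bibitem[CT11]{CT11} J.-L.~Colliot-Th\'el\`ene, \emph{Vari\'et\'es presque rationnelles, leurs points rationnels et leurs d\'eg\'en\'erescences}, in: Arithmetic Geometry, Lecture Notes in Math. \textbf{2009}, Springer, 2011, 1--44.

\bibitem[CTHS]{CTHS} J.-L.~Colliot-Th\'el\`ene, D.~Harari and A.~Skorobogatov, \emph{Compactification \'equivariante d'un tore (d'apr\`es Brylinski et K\"unnemann)}, Expo. Math. \textbf{23} (2005), 161--170.

\bibitem[CTM]{CTM} J.-L.~Colliot-Th\'el\`ene and D.~Madore, \emph{Surfaces de Del Pezzo sans point rationnel sur un corps de dimension cohomologique un}, J. Inst. Math. Jussieu \textbf{3} (2004), 1--16.

\bibitem[CTO]{CTO} J.-L.~Colliot-Th\'el\`ene and M.~Ojanguren, \emph{Vari\'et\'es unirationnelles non rationnelles: au-del\`a de l'exemple d'Artin et Mumford}, Invent. Math. \textbf{97} (1989), 141--158.

\bibitem[CTSS]{CTSS} J.-L.~Colliot-Th\'el\`ene, J.-J.~Sansuc and C.~Soul\'e, \emph{Torsion dans le groupe de Chow de codimension deux}, Duke Math. J. \textbf{50} (1983), 763--801.

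\bibitem[CTS]{CTS} J.-L.~Colliot-Th\'el\`ene and F.~Scavia, \emph{Sur l'injectivit\'e de l'application cycle de Jannsen}, arXiv:2212.05761.

\bibitem[CTV]{CTV} J.-L.~Colliot-Th\'el\`ene and C.~Voisin, \emph{Cohomologie non ramifi\'ee et conjecture de Hodge enti\`ere}, Duke Math. J. \textbf{161} (2012), 735--801.

\bibitem[ELW]{ELW} H.~Esnault, M.~Levine and O.~Wittenberg, \emph{Index of varieties over Henselian fields and Euler characteristics of coherent sheaves}, J. Algebraic Geom. \textbf{24} (2015), 693--718.

\bibitem[Fu]{Fulton} W.~Fulton, \emph{Intersection Theory}, 2nd ed., Springer, 1998.

\bibitem[GHS]{GHS} T.~Graber, J.~Harris and J.~Starr, \emph{Families of rationally connected varieties}, J. Amer. Math. Soc. \textbf{16} (2003), 57--67.

\bibitem[KS]{KS} K.~Kato and S.~Saito, \emph{Unramified class field theory of arithmetical surfaces}, Ann. of Math. \textbf{118} (1983), 241--275.

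\bibitem[Ko]{Kollar} J.~Koll\'ar, \emph{Specialization of zero cycles}, Publ. Res. Inst. Math. Sci. \textbf{40} (2004), 689--708.

\bibitem[MS]{MS} A.~Merkurjev and A.~Suslin, \emph{$K$-cohomology of Severi--Brauer varieties and the norm residue homomorphism}, Izv. Akad. Nauk SSSR Ser. Mat. \textbf{46} (1982), 1011--1046.

\bibitem[Ot]{Ottem} J.~C.~Ottem, \emph{A remark on cohomological and Chow decompositions of the diagonal}, arXiv:2611.31152.

\bibitem[PS]{PS} R.~Parimala and V.~Suresh, \emph{Zero-cycles on quadric fibrations: finiteness theorems and the cycle map}, Invent. Math. \textbf{122} (1995), 83--117.

\bibitem[Roi]{Roitman} A.~A.~Roitman, \emph{The torsion of the group of $0$-cycles modulo rational equivalence}, Ann. of Math. \textbf{111} (1980), 553--569.

\bibitem[Ros]{Rost} M.~Rost, \emph{Chow groups with coefficients}, Doc. Math. \textbf{1} (1996), 319--393.

\bibitem[Sch]{Sch} S.~Schreieder, \emph{Torsion orders of Fano hypersurfaces}, Algebra Number Theory \textbf{15} (2021), 241--270.

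\bibitem[Se]{Serre} J.-P.~Serre, \emph{Galois Cohomology}, Springer, 1997.

\bibitem[TX]{TX} Z.~Tian and Z.~Xu, \emph{Integral Tate conjecture for one-cycles and local-global principle for rationally connected varieties}, arXiv:2612.03876.

\bibitem[Wu]{Wu} P.~Wu, \emph{Approximation of sections over real curves}, arXiv:2611.41331.

\end{thebibliography}

\end{document}
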